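# Uniqueness of cylindrical tangent flows: Brakke flows and resonant minimal cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fang and Han showed that a multiplicity-one tangent flow $\mathcal C\times\mathbb R^k$ of a smooth mean curvature flow is unique under four conditions on the minimal cone $\mathcal C$. One of these, nonresonance, fails for the seven-dimensional Simons cone. We extend their theorem to locally defined integral Brakke flows and to tangent flows at $-\infty$. We also allow the principal indicial root to be resonant when the link is rigid and the Hardt–Simon foliation satisfies a nondegeneracy condition. The result covers $\mathcal C_{p,q}\times\mathbb R^k$ for every area-minimizing quadratic cone and every $k\ge1$. In particular, $\mathcal C_{3,3}\times\mathbb R^k$ and $\mathcal C_{2,4}\times\mathbb R^k$ are unique as multiplicity-one tangent cones of stationary integral varifolds.

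## 1. Introduction

### 1.1. Main theorem

Let $\mathcal C$ be a minimal hypercone with an isolated singularity. The cylinder $\bar{\mathcal C}=\mathcal C\times\mathbb R^k$ is a static mean curvature flow that is singular along an axis. We study whether a flow with one blowup equal to $\bar{\mathcal C}$ can have a different blowup at the same point.

For smooth multiplicity-one models, uniqueness was established by Schulze [Sch] for compact shrinkers, by Colding and Minicozzi [CM] for round cylinders, and by Chodosh and Schulze [CS] for asymptotically conical shrinkers. Minimal cones arise as singularity models by work of Velázquez [Vel]. Stolarski [Sto] proved their uniqueness under a mean curvature bound. Fang and Han treated isolated cones in [FH1] and cylinders in [FH2]. Their theorem applies to the quadratic cones
$$\mathcal C_{p,q}=\{(x_1,x_2)\in\mathbb R^{p+1}\times\mathbb R^{q+1}:q|x_1|^2=p|x_2|^2\}$$
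when $p+q\ge7$. It excludes the minimizing cones $\mathcal C_{3,3}$ and $\mathcal C_{2,4}$, whose cylinders carry Gaussian Jacobi fields that do not come from nearby cylinders.

The same two cones are exceptional for minimal hypersurfaces. Simon's uniqueness theorem [Si3] covers $p+q\ge7$. Székelyhidi [Sz] proved uniqueness of $\mathcal C_{3,3}\times\mathbb R$, and Firester, Tsiamis and Wang [FTW] that of $\mathcal C_{2,4}\times\mathbb R$. Both results concern area-minimizing hypersurfaces and $k=1$. To our knowledge, the case $k\ge2$ has been open even for minimizers.

**Main result.** Let $m\ge3$, $k\ge1$ and $n=m+k$. Let $\mathcal C\subset\mathbb R^{m+1}$ be a nonflat cone over a closed, connected, embedded minimal hypersurface $\Sigma\subset S^m$. Write $Z=(x,y)\in\mathbb R^{m+1}\times\mathbb R^k$, $r=|x|$ and $\langle Z\rangle=(1+|Z|^2)^{1/2}$. The multiplicity-one varifold of $\bar{\mathcal C}$ is $|\bar{\mathcal C}|$.

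Let $\mu_0<\mu_1\le\cdots$ be the eigenvalues of $\mathcal A_\Sigma=-\Delta_\Sigma-|A_\Sigma|^2$, with orthonormal eigenfunctions $\phi_j$ and $\phi_0>0$. The space of Jacobi fields of the link is $K=\ker(\mathcal A_\Sigma-(m-1))$. The conditions of [FH2] are as follows.

* **(S1)** $\mu_0>-(m-2)^2/4$. We then put $\nu_j=((m-2)^2/4+\mu_j)^{1/2}$ and $\gamma_j=-(m-2)/2+\nu_j$.
* **(S2)** $\ker\mathcal A_\Sigma=T_{\mathcal C}:=\{\langle e,\mathbf n_\Sigma\rangle:e\in\mathbb R^{m+1}\}$.
* **(S3)** No $\gamma_j$ is a negative integer.
* **(S4)** For some $B>k/2$, the varifold $|\bar{\mathcal C}|$ is the only stationary integral $n$-varifold $V$ with bounded area ratios such that $R^{-1}V\to|\bar{\mathcal C}|$ as $R\to\infty$ and
$$\int\operatorname{dist}(Z,\bar{\mathcal C})^2\langle x\rangle^{-2}\langle y\rangle^{-2B}\,\mathrm dV<\infty .$$

We abbreviate
$$\nu=\nu_0,\qquad\gamma=\gamma_0<0,\qquad\gamma^-=\gamma-2\nu,\qquad\kappa=1-\gamma,\qquad\text{so that}\quad 2\kappa+2\nu=m.$$

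Suppose that $\mathcal C$ satisfies (S1) and is strictly minimizing. By Hardt and Simon [HS] (see also [ES, §2.1]), the two sides of $\mathcal C$ are foliated by the dilates of two smooth, strictly star-shaped minimal hypersurfaces $\Gamma_\pm$. After a dilation, $\Gamma_\pm$ is near infinity the normal graph over $\mathcal C$ of $\pm v_\pm$, where
$$v_\pm=r^\gamma\phi_0+O(r^{\gamma-\alpha_0})\quad\text{for some }\alpha_0>0,\tag{1.1}$$
with the corresponding derivative bounds. The minimal surface equation gives $(\Delta_{\mathcal C}+|A_{\mathcal C}|^2)v_\pm=O(r^{2\gamma-3})$. If $2\nu<\kappa$, projecting onto $\phi_0$ and integrating the resulting ODE defines numbers $b_\pm$ by
$$\int_\Sigma v_\pm(r\,\cdot)\,\phi_0=r^\gamma+b_\pm r^{\gamma^-}+O(r^{2\gamma-1}).\tag{1.2}$$

Our alternative to (S3) is the following.

* **(R) Nondegenerate resonance.** The cone is strictly minimizing, and $K$ consists of normal components of rotations. The root $\gamma_0$ is a negative integer, no other $\gamma_j$ is, and $2\nu<\kappa$. Finally, $b_++b_-\neq0$ if $\gamma$ is even, and $b_+b_->0$ if $\gamma$ is odd.

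Tangent flows are always considered at negative times.

**Theorem 1.1 (Uniqueness).** *Assume (S1), (S2), (S4), and either (S3) or (R).*

1. *Let $M_t$ be an $n$-dimensional integral Brakke flow in an open set $\Omega\subset\mathbb R^{n+1}$ for $t_1<t<t_0$, and let $X_0\in\Omega$. If one tangent flow at $(X_0,t_0)$ is the static flow $|\bar{\mathcal C}|$, then all of them are.*
2. *Let $M_t$ be an ancient integral Brakke flow in $\mathbb R^{n+1}$ with bounded area ratios. If one tangent flow at $-\infty$ is the static flow $|\bar{\mathcal C}|$, then all of them are.*

Theorem 1.1 of [FH2] is the case of part 1 in which (S3) holds and the flow is smooth, embedded and proper in $\mathbb R^{n+1}$. Under (R), condition (S4) is automatic by the next result, which [FH2] proves for quadratic cones with $p+q\ge7$.

**Proposition 1.2.** *If $\mathcal C$ satisfies (S1) and is strictly minimizing, then (S4) holds for every $k\geq 1$.*

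**Corollary 1.3.** *Let $k\ge1$, and let $p,q\ge1$ with $p+q\ge7$, or with $p+q=6$ and $p,q\ge2$. Then Theorem 1.1 applies to $\bar{\mathcal C}=\mathcal C_{p,q}\times\mathbb R^k$. In particular, if $|\bar{\mathcal C}|$ is a tangent cone of a stationary integral $n$-varifold in $\mathbb R^{n+1}$, at an interior point or at infinity, then it is the only tangent cone there.*

The proof also gives a rate and a rigidity statement. Let $\theta\in(0,\frac12]$ be the Łojasiewicz exponent in (2.5), and set
$$\varsigma=\frac1{2-2\theta}\ \text{ under (S3)},\qquad\varsigma=\frac{\kappa}{\kappa+2\nu}\ \text{ under (R)}.$$
In both cases $\frac12<\varsigma\le1$.

**Theorem 1.4.** *Assume the cone hypotheses of Theorem 1.1.*

1. *In Theorem 1.1(1), the localized Gaussian area excess (2.1) satisfies $E(s)\le Cs^{-\varsigma/(1-\varsigma)}$ for large $s$ if $\varsigma<1$, and decays exponentially if $\varsigma=1$. For $\mathcal C_{3,3}$ and $\mathcal C_{2,4}$ the bound is $Cs^{-3}$.*
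2. *Fix $\Lambda$. Let $V$ be an integral varifold with $\mathbf H+Z^\perp/2=0$ and area ratios at most $\Lambda$. If $V$ is sufficiently close to $|\bar{\mathcal C}|$, then it is a rotation of $|\mathcal C'\times\mathbb R^k|$ for a minimal cone $\mathcal C'$ whose link is a small graph over $\Sigma$.*

We do not claim that the rate is optimal. The non-minimizing cone $\mathcal C_{1,5}$ and the unstable quadratic cones are not covered.

### 1.2. Strategy and organization

We follow the scheme of [FH2]. We fit a reference cylinder, normalize the distance to it, identify the limiting Jacobi field, and deduce a discrete Łojasiewicz inequality.

**(A) Nonconcentration for varifolds.** A Hardy inequality controls the tilt up to the mass lying outside a thin conical neighborhood of the cylinder. We bound this mass at unit scale by compactness, and then average over scales and axial centers. This replaces the space-time selection argument of [FH2] and needs no smoothness. The stationary rigidity theorem and the two product vector fields used here come from [FH2].

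**(B) Barriers.** Under (R) we measure distance by the Hardt–Simon leaves that trap the flow. This idea is due to Székelyhidi [Sz] and was developed in [ES], in the stationary setting. A polynomial weight lets one parabolic barrier control both the axis and spatial infinity.

**(C) The resonant fields.** Near the axis, a resonant field of size $\eta$ is approximately $\eta\,\Pi(y)r^\gamma\phi_0$ for a polynomial $\Pi$. At scale $\eta^{1/\kappa}$ and almost every $y$, the flow resembles a leaf times $\mathbb R^k$. Two Green identities then force
$$\int_{\mathbb R^k}\bigl(b_+\Pi_+^{m/\kappa}+b_-\Pi_-^{m/\kappa}\bigr)e^{-|y|^2/4}\,\mathrm dy=0,\tag{1.3}$$
where $\Pi_\pm=\max\{\pm\Pi,0\}$. Hence $\Pi=0$. That $b_\pm$ gives an obstruction was discovered for $k=1$ in [Sz, FTW], by gluing leaves into the link. We construct no comparison surface, so the zeros of $\Pi$ cause no difficulty and $k$ is arbitrary.

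**Organization.** Section 2 contains the first variation estimates and the linearization. Section 3 carries out (A), and Section 4 carries out (B) and (C). The main theorems are proved in Section 5, and Section 6 treats the quadratic cones.

## 2. Preliminary estimates

We assume (S1) throughout and identify an integral varifold with its weight measure. Integrands may depend on the tangent hyperplane $S$, whose unit normal is $\mathbf n=(\mathbf n_x,\mathbf n_y)$. The ambient derivative is $D$, and $\nabla$ is its projection onto $S$. We extend $\phi_0$ to a smooth positive function of degree zero on $\mathbb R^{m+1}\setminus\{0\}$.

### 2.1. The localized rescaled flow

After a translation and a dilation, the local form of Huisken's monotonicity formula [Hui] lets us assume that $M_t$ is defined in $B_4\times[-1,0)$, with $M_t(B_R(X))\le\Lambda R^n$ for all balls in $B_4$. Constants may depend on $\bar{\mathcal C}$ and $\Lambda$.

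Let $N_s=e^{s/2}M_{-e^{-s}}$, and let $\mathcal N_s$ be the time slices of its space-time support. Put
$$\rho_{Z_0,h}=(4\pi h)^{-n/2}e^{-|Z-Z_0|^2/4h},\qquad\rho=\rho_{0,1},\qquad\Phi=\mathbf H+Z^\perp/2.$$
Let $\bar{\mathfrak m}=\rho|\bar{\mathcal C}|$, with total mass $\Theta$. Fix a radial cutoff $\chi\in C_c^\infty(B_1)$ equal to one on $B_{1/2}$, set $\chi_s(Z)=\chi(e^{-s/2}Z)$, and define
$$\mathfrak m_s=\chi_s^2\rho N_s,\qquad E(s)=\mathfrak m_s(\mathbb R^{n+1})-\Theta+e^{-s},\qquad G(s)^2=\int|\Phi|^2\,\mathrm d\mathfrak m_s+e^{-s}.\tag{2.1}$$
Covering the axis by balls gives, for all $p\geq0$ and $\delta>0$,
$$\int_{\{r<\delta\}}\langle Z\rangle^p\,\mathrm d\mathfrak m_s\le C_p\min\{\delta^m,1\}.\tag{2.2}$$

For compactly supported $\varphi\ge0$, Brakke's inequality reads, in integrated form,
$$\frac{\mathrm d}{\mathrm ds}\int\varphi\rho\,\mathrm dN_s\le\int(\partial_s\varphi+D\varphi\cdot\Phi-\varphi|\Phi|^2)\rho\,\mathrm dN_s.$$
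Take $\varphi=\chi_s^2\psi$ with $0\le\psi\le1$ and $|D\psi|\le1$. Since $\rho\le\exp(-e^s/16)$ where $D\chi_s\neq0$, Young's inequality gives, for large $s$,
$$\frac{\mathrm d}{\mathrm ds}\int\psi\,\mathrm d\mathfrak m_s\le\int\bigl(D\psi\cdot\Phi-\tfrac12\psi|\Phi|^2\bigr)\mathrm d\mathfrak m_s+\tfrac12e^{-s}.$$
Let $\|\mathfrak m\|_*$ be the supremum of $|\int\psi\,\mathrm d\mathfrak m|$ over such $\psi$. Testing with $1$, $\psi$ and $1-\psi$, we obtain for large $s\le s'$
$$\int_s^{s'}G^2\le2\bigl(E(s)-E(s')\bigr),\qquad\|\mathfrak m_s-\mathfrak m_{s'}\|_*\le C\int_s^{s'}G+E(s)-E(s').\tag{2.3}$$

Estimates on a single slice are asserted at those large times at which $N_s$ is an integral varifold with $\mathbf H\in L^2_{\rm loc}$. Almost every large time qualifies. Write $\operatorname{div}_\rho X=\operatorname{div}_SX-\frac12Z\cdot X$, and let $\|\cdot\|$ be the norm of $L^2(\mathfrak m_s)$. The first variation formula gives
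$$\Bigl|\int\operatorname{div}_\rho X\,\mathrm d\mathfrak m_s\Bigr|\le G\|X^\perp\|+e^{-s}\|X\|\le2G\|X\|.\tag{2.4}$$
By (2.2), it suffices that $X$ be locally Lipschitz and $C^1$ off the axis.

We call the flow **$\varepsilon$-close on an interval $J$** if $s\ge1/\varepsilon$ and $\|\mathfrak m_s-\bar{\mathfrak m}\|_*\le\varepsilon$ for all $s\in J$. We use two standard facts.

**(C1)** Suppose that flows are $\varepsilon_i$-close on $s_i+J$, with $\varepsilon_i\to0$. After shifting time by $s_i$, their supports accumulate only on $\bar{\mathcal C}$ at interior times of $J$, and the convergence is smooth and single-sheeted off the axis. This follows from monotonicity and Brakke's regularity theorem [Bra, KT, Ton].

**(C2)** For each $R$ there is $\varepsilon>0$ such that a flow which is $\varepsilon$-close on $[s-1,s]$ satisfies
$$\int_{B_1(Z_0)}\rho_{Z_0,h}\,\mathrm dN_s\le\Theta+1/R\qquad(|Z_0|\le R,\ 0<h\le1).$$
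Indeed, up to $Ce^{-s}$, local monotonicity bounds the left side by a Gaussian integral at time $s-1$ whose variance is comparable to one. Every Gaussian integral of the minimal cone $\bar{\mathcal C}$ is at most $\Theta$.

### 2.2. Reference cylinders

We use Simon's analytic reduction [Si1] in the form given in [FH2, Proposition 2.1 and the discussion following it]. It provides cones $\mathcal C_a$, for small $a\in K$, and an analytic map $a\mapsto\mathfrak q(a)\in K$ with $\mathfrak q(0)=0$ and $D\mathfrak q(0)=0$. The link of $\mathcal C_a$ is the graph over $\Sigma$ of a function $a+O(|a|^2)$ that depends analytically on $a$ and tends smoothly to zero with $a$. The mean curvature of $\mathcal C_a$ is $-\mathfrak q(a)/(r\mathfrak w_a)$, where $\mathfrak w_a\to1$ smoothly on $\Sigma$. The Gaussian area $f(a)$ of $\mathcal C_a\times\mathbb R^k$ satisfies
$$|f(a)-\Theta|^{1-\theta}\le C|\mathfrak q(a)|\quad\text{for some }0<\theta\le\tfrac12.\tag{2.5}$$

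For $z=(a,\mathsf B)\in K\times\operatorname{Hom}(\mathbb R^k,\mathbb R^{m+1})$, let $\bar{\mathcal C}_z$ be the image of $\mathcal C_a\times\mathbb R^k$ under the exponential of $(x,y)\mapsto(\mathsf By,-\mathsf B^*x)$. The parameter ranges over a closed ball $\mathcal Z$ about zero, which we may shrink finitely many times. The normal velocities of this family at $z=0$ span
$$\mathcal G=rK\oplus\textstyle\bigoplus_{j=1}^ky_jT_{\mathcal C}.$$
If $\bar{\mathcal C}\subset\bar{\mathcal C}_z$, then the singular axes agree and so do the links, whence $z=0$.

Under (R), the inverse function theorem shows that the rotated copies of $\Sigma$ exhaust the reduced family, as in the proof of [FH2, Proposition 5.1]. In that case $\mathfrak q\equiv0$, $f\equiv\Theta$, and $\bar{\mathcal C}_z=O_z\bar{\mathcal C}$ for rotations $O_z$ that depend smoothly on $z$, with $O_0=\mathrm{Id}$.

When $z$ is fixed, $x$, $y$ and $r$ denote coordinates aligned with $\bar{\mathcal C}_z$. Let $d=d_z(x)$ be the signed distance to $\bar{\mathcal C}_z$ in a thin conical neighborhood. Extend it, continuously in $z$, to a function of degree one that is smooth off the axis and satisfies $|d|\asymp\operatorname{dist}(\cdot,\bar{\mathcal C}_z)$. Set
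$$\mathfrak e=r^{-2}d^2+|\nabla d|^2,\qquad\mathfrak e'=|\mathbf n_y|^2+r^2\langle x\rangle^{-2}\mathfrak e .$$
Extend $|A|^2=|A_{\bar{\mathcal C}_z}|^2$ smoothly with degree $-2$. For every hyperplane $S$,
$$\operatorname{tr}_SD^2d=-|A|^2d+O\bigl((\mathfrak e+|\mathfrak q|)/r\bigr),\qquad|\mathbf n_y|^2+r^{-2}(x\cdot\mathbf n)^2\le C\mathfrak e.\tag{2.6}$$
Near the cylinder this follows from the formula for the curvatures of parallel hypersurfaces, together with $D^2d\,(Dd)=0$ and $x\cdot Dd=d$. Elsewhere it holds because $\mathfrak e\ge c$.

### 2.3. Tilt and Gaussian area

**Lemma 2.1.** *There is $\varepsilon_1>0$ such that, with $\mathcal B=\{|d|\ge\varepsilon_1r\}$, every locally Lipschitz $\zeta$ that is $C^1$ off the axis satisfies*
$$\int\zeta^2\mathfrak e\,\mathrm d\mathfrak m_s\le C\int\Bigl[(\zeta^2+|D\zeta|^2)d^2+\zeta^2(|\mathfrak q|^2+\mathbf 1_{\mathcal B})\Bigr]\mathrm d\mathfrak m_s+CG\|\zeta^2d\|.$$

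We will often use this together with $\mathbf 1_{\mathcal B}\le Cd^2/r^2$.

*Proof.* Let $\psi=r^{-(m-2)/2}\phi_0$ and $Y=d\,Dd-d^2D\log\psi$. Then
$$\operatorname{div}_SY=|\nabla d-d\,\nabla\log\psi|^2+d\operatorname{tr}_SD^2d-d^2\psi^{-1}\operatorname{tr}_SD^2\psi.$$
On $\bar{\mathcal C}$ we have $(\Delta+|A|^2)\psi=-\nu^2r^{-2}\psi$. For small $a$ it follows that
$$|A|^2+\psi^{-1}\operatorname{tr}_SD^2\psi\le(-\tfrac12\nu^2+C\sqrt{\mathfrak e})\,r^{-2}.$$
By (2.6), for small $\varepsilon_1$,
$$\operatorname{div}_SY\ge2c\,\mathfrak e-Cr^{-1}|d|(\mathfrak e+|\mathfrak q|)\ge c\,\mathfrak e-C|\mathfrak q|^2-C\mathbf 1_{\mathcal B}.$$
Also $|Y|\le C|d|$, $|Y^\top|\le C|d|\sqrt{\mathfrak e}$ and $Z\cdot Y=\frac m2d^2$. Apply (2.4) to $\zeta^2Y$ and use Young's inequality. ∎

Put $\mathcal D_x=m+x\cdot D-r^2/2$ and $\mathcal D_y=k+y\cdot D-|y|^2/2$. For $X=\varphi_1x+\varphi_2y$, differentiation gives
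$$\operatorname{div}_\rho X=\mathcal D_x\varphi_1+\mathcal D_y\varphi_2+(\varphi_1-\varphi_2)|\mathbf n_y|^2-(x\cdot\mathbf n)D_{\mathbf n}\varphi_1-(y\cdot\mathbf n)D_{\mathbf n}\varphi_2.\tag{2.7}$$
The next proof uses the vector field of [FH2, Proposition 2.7].

**Lemma 2.2.** *If the flow is sufficiently close on $[s-1,s+1]$ and $z\in\mathcal Z$, then*
$$|E(s)|\le|f(a)-\Theta|+C\Bigl(\int\mathfrak e'\,\mathrm d\mathfrak m_s+G^2+|\mathfrak q|^2\Bigr).$$

*Proof.* Choose smooth, compactly supported radial functions $g_1(x)$ and $g_2(y)$, with $g_1=0$ near zero. Normalize them to have mean one for $r^{m-1}e^{-r^2/4}\mathrm dr$ and $e^{-|y|^2/4}\mathrm dy$ respectively. Let
$$f_1=r^{-m}e^{r^2/4}\int_0^r(1-g_1(t))\,t^{m-1}e^{-t^2/4}\,\mathrm dt,$$
and define $f_2(|y|)$ in the same way from $g_2$ and $k$. These functions are smooth and solve $\mathcal D_xf_1=1-g_1$ and $\mathcal D_yf_2=1-g_2$. By the normalization, $f_j(t)=O(t^{-2})$ and $f_j'(t)=O(t^{-3})$ at infinity.

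For the bounded field $X=f_1x+g_1f_2y$, (2.6) and (2.7) give
$$|\operatorname{div}_\rho X-1+g_1g_2|+|X^\perp|^2\le C\mathfrak e'.$$
Hence $|\int(1-g_1g_2)\,\mathrm d\mathfrak m_s|\le C(\int\mathfrak e'\,\mathrm d\mathfrak m_s+G^2)$ by (2.4).

Near the support of $g_1g_2$, (C1) writes $N_s$ as a normal graph over $\bar{\mathcal C}_z$ of a function $u$ with small $C^1$ norm. Passing to the graph preserves $y$ and replaces $r^2$ by $r^2+u^2$. The Jacobian is $1+O(u^2+|\nabla u|^2+|\mathfrak q|^2)$. Since $\int_{\bar{\mathcal C}_z}g_1g_2\rho=f(a)$, we get
$$\Bigl|\int g_1g_2\,\mathrm d\mathfrak m_s-f(a)\Bigr|\le C\Bigl(\int\mathfrak e'\,\mathrm d\mathfrak m_s+|\mathfrak q|^2\Bigr).$$
Finally, $e^{-s}\le G^2$. ∎

### 2.4. Normalized limits

Let $\mathscr L=\Delta+|A|^2-\frac12Z\cdot\nabla+\frac12$ on $\operatorname{Reg}\bar{\mathcal C}$. We need two facts from [FH2, Proposition 2.2 and Lemma 2.3]. First, the Laguerre–Hermite functions
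$$e_{jl\alpha}=r^{\gamma_j}\mathrm L_l^{\nu_j}(r^2/4)\,\mathrm H_\alpha(y)\,\phi_j$$
form an orthogonal basis of $L^2(\bar{\mathfrak m})$, and $\mathscr Le_{jl\alpha}=\frac12(1-\gamma_j-2l-|\alpha|)e_{jl\alpha}$. Second, $\langle\mathscr LU,e_{jl\alpha}\rangle=\langle U,\mathscr Le_{jl\alpha}\rangle$ whenever $U$ is smooth off the axis, $U$ and $\mathscr LU$ lie in $L^2(\bar{\mathfrak m})$, and $U/r$ is square integrable on bounded sets.

Fix $L\ge1$ and $J=[-2,L+2]$. Consider flows that are $\varepsilon_i$-close on $s_i+J$, where $\varepsilon_i\to0$. Put $\Delta_i=E(s_i-2)-E(s_i+L+2)$. Suppose that $z_i\in\mathcal Z$ and $0<\eta_i\to0$ satisfy
$$|\mathfrak q(a_i)|\le\eta_i,\qquad\Delta_i=o(\eta_i^2),\qquad\int_{s_i}^{s_i+1}\!\!\int d_{z_i}^2\,\mathrm d\mathfrak m_s\,\mathrm ds\le C_*\eta_i^2.\tag{2.8}$$
Every limit $z$ of the $z_i$ then satisfies $\bar{\mathcal C}\subset\bar{\mathcal C}_z$, so $z_i\to0$. Suppose further that
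$$\limsup_{i\to\infty}\eta_i^{-2}\int_{s_i}^{s_i+1}\!\!\int_{B_R}r^{-2}d_{z_i}^2\,\mathrm d\mathfrak m_s\,\mathrm ds<\infty\quad\text{for every }R.\tag{2.9}$$
Let $u_i$ be the graph functions over $\bar{\mathcal C}_{z_i}$ given by (C1), with time measured from $s_i$.

**Lemma 2.3.** *Assume (S2), and (S3) or (R). Along a subsequence, $u_i/\eta_i$ converges locally smoothly on $\operatorname{Reg}\bar{\mathcal C}\times\operatorname{int}J$ to a time-independent field*
$$U=U_{\mathcal G}+r^\gamma P(r^2,y)\phi_0,\qquad U_{\mathcal G}\in\mathcal G,\qquad P=\sum_{2l+|\alpha|=\kappa}c_\alpha\mathrm L^\nu_l(r^2/4)\mathrm H_\alpha(y).$$
*Under (S3), $P=0$. Whenever $P=0$, there are $z_i'\in\mathcal Z$ such that*
$$|z_i'-z_i|\le C\sqrt{C_*}\,\eta_i,\qquad\mathfrak q(a_i')=o(\eta_i),\qquad\sup_{s_i\le s\le s_i+L}\ \sup_{\mathcal N_s\cap\mathcal K}|d_{z_i'}|=o(\eta_i)$$
*for every compact $\mathcal K$ disjoint from the axis. The constant $C$ does not depend on $L$.*

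*Proof.* On compact regular sets $|\partial_su_i|\le2|\Phi|$, so $\partial_su_i/\eta_i\to0$ in $L^2_{\rm loc}$ by (2.3). Together with (2.8), this bounds $u_i/\eta_i$ in $L^2_{\rm loc}(\operatorname{Reg}\bar{\mathcal C}\times\operatorname{int}J)$.

The graph equation has the form $\partial_su_i=\mathscr L_iu_i-\mathfrak q(a_i)/(r\mathfrak w_{a_i})$, where the coefficients of the linear operators $\mathscr L_i$ converge locally smoothly to those of $\mathscr L$. Pass to a subsequence with $\mathfrak q(a_i)/\eta_i\to\xi\in K$. Interior estimates give a time-independent limit $U$ with $\mathscr LU=\xi/r$ and $\int U^2\,\mathrm d\bar{\mathfrak m}\le C_*$. By (2.9), $U/r$ is square integrable on bounded sets.

Pairing the equation with $r\xi\in\ker\mathscr L$ gives $\xi=0$. Thus $U$ is a combination of the $e_{jl\alpha}$ with $\gamma_j+2l+|\alpha|=1$. By (S2), the roots $\gamma_j=1$ and $\gamma_j=0$ give $\mathcal G$. The only other possibility is $j=0$ under (R).

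If $P=0$, choose $\dot z$ with normal velocity $U$ and $|\dot z|\le C\sqrt{C_*}$, and set $z_i'=z_i+\eta_i\dot z$. On compact regular sets, $\bar{\mathcal C}_{z_i'}$ is the graph of $\eta_iU+o(\eta_i)$ over $\bar{\mathcal C}_{z_i}$. Finally, $\xi=0$ and $D\mathfrak q(0)=0$ give $\mathfrak q(a_i')=o(\eta_i)$. ∎

## 3. Concentration at the axis and stationary rigidity

In this section we assume (S4). It enters only through the following result.

**Theorem A** ([FH2, Proposition 3.9]). *Assume (S1) and (S4). Let $V$ be a stationary integral varifold with bounded area ratios and $R^{-1}V\to|\bar{\mathcal C}|$. Suppose that $\int_{B_R}\operatorname{dist}(Z,\bar{\mathcal C})^2\,\mathrm dV\le CR^p$ for all $R\ge1$ and some $p<\min\{n+2,k+2+2\nu\}$. Then $V=|\bar{\mathcal C}|$.*

Put $\sigma=\frac12\min\{1,\nu\}$ and $\omega(Z)=\min\{r^\sigma,r^{-\sigma}\}\langle y\rangle^{-k-\sigma}$.

**Lemma 3.1.** *For every $\tau>0$ there is $R\geq 4$ with the following property. Let $|a|\le1/R$. Let $V$ be an integral varifold in $B_R$ with area ratios at most $\Lambda$, with $\mathbf H\in L^2$, and with $\int\rho_{0,h}\,\mathrm dV\le\Theta+1/R$ for $0<h\le R$. Then, relative to $\mathcal C_a\times\mathbb R^k$,*
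$$V\bigl(\mathcal B\cap\{1\le r\le2,\ |y|\le1\}\bigr)\le\int_{B_R}\bigl(\tau\omega\mathfrak e+R|\mathbf H|^2\bigr)\mathrm dV.$$

*Proof.* Suppose that $V_i$ and $a_i$ violate the inequality for $R=i$, and call the left side $v_i$. Then $0<v_i\le C$ and
$$\int\omega\mathfrak e\,\mathrm dV_i\le v_i/\tau,\qquad\int|\mathbf H|^2\,\mathrm dV_i\le v_i/i.\tag{3.1}$$
By Allard's compactness theorem [All], a subsequence converges to a stationary integral varifold $V$ whose density at infinity is at most $\Theta$. The first bound in (3.1) gives
$$\int_{B_R}\operatorname{dist}(Z,\bar{\mathcal C})^2\,\mathrm dV\le C_\tau R^{k+2+2\sigma}\qquad(R\ge1).$$
The exponent is less than $n+2$, so every blowdown of $V$ is supported in $\bar{\mathcal C}$. If $V\ne0$, the constancy theorem and the density bound show that every blowdown is $|\bar{\mathcal C}|$, and Theorem A gives $V=|\bar{\mathcal C}|$. Thus $V$ is either zero or $|\bar{\mathcal C}|$, and $v_i\to0$.

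Choose a cutoff $\zeta$, compactly supported off the axis, that equals one on $\{1\le r\le2,\ |y|\le1\}$. Apply the Michael–Simon inequality [Si2, §18] to $|\zeta d|^{2(n-1)/(n-2)}$. With the Cauchy–Schwarz inequality and (3.1), this gives
$$v_i^{(n-2)/n}\le C\int\bigl(|\nabla(\zeta d)|^2+\zeta^2d^2|\mathbf H|^2\bigr)\mathrm dV_i\le C_\tau v_i.$$
This contradicts $0<v_i\to0$. ∎

**Proposition 3.2.** *Write $I=\int d^2\,\mathrm d\mathfrak m_s+G^2+|\mathfrak q|^2$.*

1. *For each $R_1$ there are $\varepsilon>0$ and $C$ such that $\int_{\{|y|<R_1\}}\mathfrak e\,\mathrm d\mathfrak m_s\le CI$ whenever $|z|\le\varepsilon$ and the flow is $\varepsilon$-close on $[s-1,s]$.*
2. *After shrinking $\mathcal Z$, there is a compact set $\mathcal K$ disjoint from the axis such that, if $z\in\mathcal Z$ and the flow is sufficiently close on $[s-1,s]$,*
$$\int(d^2+\mathfrak e')\,\mathrm d\mathfrak m_s\le C\Bigl(\int_{\mathcal K}d^2\,\mathrm d\mathfrak m_s+G^2+|\mathfrak q|^2\Bigr).\tag{3.2}$$

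*Proof.* **Step 1. Averaging over scales and centers.** In this step constants may depend on $R_1$. Let $\varpi(y)=(R_1+2-\langle y\rangle)_+$. Given $\tau>0$, take $R$ from Lemma 3.1, and let $0<\delta_0\le(2R(R_1+2))^{-1}$.

Put $\mathcal B_0=\mathcal B\cap\{0<r\le\delta_0\varpi/2\}$. Almost everywhere on $\mathcal B\setminus\mathcal B_0$ we have $\varpi^4\le C_{\delta_0}d^2$. Lemma 2.1 with $\zeta=\varpi^2$ therefore gives
$$\int\varpi^4\mathfrak e\,\mathrm d\mathfrak m_s\le C_{\delta_0}I+C\int_{\mathcal B_0}\varpi^4\,\mathrm dN_s.\tag{3.3}$$

Let $Z_0=(0,y_0)$ and $0<\delta\le\delta_0\varpi(y_0)$. For small $\varepsilon$, (C2) allows us to apply Lemma 3.1 to $\delta^{-1}(N_s-Z_0)$. We obtain
$$N_s\bigl(\mathcal B\cap\{\delta\le r\le2\delta,\ |y-y_0|\le\delta\}\bigr)\le\int_{B_{R\delta}(Z_0)}\Bigl[\tau\,\omega\Bigl(\frac{Z-Z_0}\delta\Bigr)\mathfrak e+R\delta^2|\mathbf H|^2\Bigr]\mathrm dN_s.$$
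On this ball $r\le1$ and $\frac12\le\varpi(y)/\varpi(y_0)\le\frac32$.

Multiply by $\varpi(y_0)^4\delta^{-k-1}$ and integrate in $y_0$ and $\delta$. A point $(x,y)\in\mathcal B_0$ is counted on the left for all $\delta\in[r/2,r]$ and $|y_0-y|\le\delta$. On the right,
$$\iint\omega\Bigl(\frac{Z-Z_0}\delta\Bigr)\frac{\mathrm dy_0\,\mathrm d\delta}{\delta^{k+1}}\le C\int_0^\infty\min\Bigl\{\frac r\delta,\frac\delta r\Bigr\}^\sigma\frac{\mathrm d\delta}\delta\le C.$$
Consequently
$$\int_{\mathcal B_0}\varpi^4\,\mathrm dN_s\le C\int_{\{r\le1\}}\varpi^4\bigl(\tau\mathfrak e+R^{k+1}\delta_0^2|\mathbf H|^2\bigr)\mathrm dN_s.$$
On the bounded set $\{r\le1,\ \varpi>0\}$, the measures $N_s$ and $\mathfrak m_s$ are comparable, and $|\mathbf H|^2\le2|\Phi|^2+C\mathfrak e$ by (2.6). Choose first $\tau$ and then $\delta_0$ small, and absorb the terms containing $\mathfrak e$ into (3.3). This proves part 1.

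**Step 2. Axial tilt.** Let $\zeta=r/\langle x\rangle$. Lemma 2.1 gives $\int\zeta^2\mathfrak e\,\mathrm d\mathfrak m_s\le CI$.

Next we use the field of [FH2, Lemma 3.11]. Let $h_1(r)$ be a cutoff that equals one for $r\le1$ and zero for $r\ge2$, and let $h_2=\langle y\rangle^{-2}$. In (2.7), take $\varphi_1=-h_1\mathcal D_yh_2$ and $\varphi_2=h_2\mathcal D_xh_1$. Then $X$ is bounded and $\mathcal D_x\varphi_1+\mathcal D_y\varphi_2=0$. Moreover $\varphi_1-\varphi_2=\frac12+O(\langle y\rangle^{-2})$ for $r\le1$, and
$$|D_{\mathbf n}\varphi_1|\le C(|x\cdot\mathbf n|+|\mathbf n_y|),\qquad|D_{\mathbf n}\varphi_2|\le C\bigl(\langle y\rangle^{-2}|x\cdot\mathbf n|+\langle y\rangle^{-3}|\mathbf n_y|\bigr).$$
By (2.6), $(x\cdot\mathbf n)^2\le C\zeta^2\mathfrak e$ for $r\le2$, and $|\mathbf n_y|^2\le C\zeta^2\mathfrak e$ for $r\ge1$. Thus everywhere
$$\operatorname{div}_\rho X\ge\bigl(\tfrac14-C\langle y\rangle^{-2}\bigr)|\mathbf n_y|^2-C\zeta^2\mathfrak e,\qquad|X^\perp|^2\le C\mathfrak e'.$$
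Now (2.4), Young's inequality, and part 1 with a fixed large $R_1$ give $\int\mathfrak e'\,\mathrm d\mathfrak m_s\le CI$.

**Step 3. The Gaussian tail.** For $R\ge1$ take $X=d^2Z/(R^2+|Z|^2)$, so that $|X|\le C|d|$. Since $Z^\top\cdot Dd=d-Z^\perp\cdot Dd$ and $|Z^\perp|\le C\langle Z\rangle\sqrt{\mathfrak e'}$,
$$\operatorname{div}_\rho X\le-\tfrac14d^2\,\mathbf 1_{\{|Z|\ge R\}}+CR^{-1}(d^2+\mathfrak e').$$
Hence $\int_{\{|Z|\ge R\}}d^2\,\mathrm d\mathfrak m_s\le CR^{-1}I+CRG^2$. Fix $R$ so that the first term is at most $I/4$. By part 1,
$$\int_{B_R\cap\{r<\delta\}}d^2\,\mathrm d\mathfrak m_s\le C_R\delta^2I\le I/4$$
for a small fixed $\delta$. This proves (3.2) with $\{r\ge\delta,\ |Z|\le R\}$ in place of $\mathcal K$. For all small $z$, this set lies in one compact set disjoint from the axis of $\bar{\mathcal C}$. ∎

## 4. Hardt–Simon barriers and the resonant fields

Throughout this section $\mathcal C$ is strictly minimizing.

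### 4.1. Barriers

The following maximum principle is well known; compare [Ilm, §10] and [AS].

**Lemma 4.1.** *Let $\mathcal M$ be the space-time support of an integral Brakke flow, and let $(X_1,t_1)\in\mathcal M$ lie after the initial time. Suppose that a smooth function $F$, restricted to $\mathcal M\cap\{t\le t_1\}$, has a local maximum there. Then at that point $\nabla F=0$ and $\operatorname{tr}_SD^2F\le\partial_tF$ for some hyperplane $S$.*

For the rescaled flow, $\partial_t$ is replaced by $\partial_s+\frac12Z\cdot D$.

*Proof.* Suppose not. For large $A$, the function $\tilde F=e^{AF}-|X-X_1|^4-(t-t_1)^2$ then satisfies $\partial_t\tilde F<\operatorname{tr}_SD^2\tilde F$ for all $S$ near the point, and its maximum is strict.

Use $\varphi=(\tilde F-\tilde F(X_1,t_1)+\epsilon)_+^3$ locally in Brakke's inequality, with $\epsilon$ small. The integral $\int\varphi\,\mathrm dM_t$ starts at zero and does not increase. Hence the flow vanishes in a backward neighborhood of $(X_1,t_1)$. But the Gaussian density at a point of $\mathcal M$ is at least one. ∎

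Define $\ell(x)$ off $\mathcal C$ by $x\in e^{\ell}\Gamma_\pm$. Put $T=\pm e^{\kappa\ell}$, with $T=0$ on $\mathcal C$, and let $\Gamma_t=\{T=t\}$. The function $T$ has degree $\kappa$. By (1.1),
$$|T|\asymp r^{-\gamma}|d|,\qquad T=(1+o(1))\frac d{r^\gamma\phi_0}\quad\text{as }d/r\to0.\tag{4.1}$$

Let $\mathbf N=D\ell/|D\ell|$ and $\mathsf h=x\cdot\mathbf N=|D\ell|^{-1}$. Write $D'$ for the projection of $D$ onto $\mathbf N^\perp\subset\mathbb R^{n+1}$. On $\Gamma_\pm$, (1.1) gives $\mathsf h=(\kappa+o(1))r^\gamma\phi_0$ at infinity, with derivatives. By homogeneity, $\mathsf h\asymp|d|$ and $|D'\log\mathsf h|\le C/r$ everywhere off $\bar{\mathcal C}$. Define
$$\mathcal P\varphi=\operatorname{tr}_{\mathbf N^\perp}D^2\varphi+2D'\log\mathsf h\cdot D'\varphi.$$
Since the leaves are minimal, $\mathcal P$ is a drift Laplacian on each $\Gamma_t\times\mathbb R^k$ with $t\ne0$.

**Lemma 4.2.**

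1. *If $\nabla(\ell+\varphi)=0$ for a hyperplane $S$ at a point off $\bar{\mathcal C}$, then*
$$\operatorname{tr}_SD^2(\ell+\varphi)=\mathcal P\varphi+O\bigl(|D\varphi|^2+r|D\varphi||D^2\varphi|\bigr).$$
2. *There is a smooth positive function $g$ of degree one on $\mathbb R^{m+1}\setminus\{0\}$ with $\mathcal P\log g\ge cr^{-2}$. In particular $\mathcal Pg\ge c/r$.*

The function $g$ plays the role of the subsolutions $F_a$ in [ES, §3].

*Proof.* For unit vectors $e,e'\perp\mathbf N$ we have $|D^2\ell(e,e')|\le C/(r\mathsf h)$ and $D^2\ell(\mathbf N,e)=-\mathsf h^{-2}D_e\mathsf h$. Together with $D^2\ell(x,\cdot)=-D\ell$, this gives $|D^2\ell|\le C\mathsf h^{-2}$.

The vector $\mathbf N+\mathsf hD\varphi$ is normal to $S$. For a suitable sign of $\mathbf n$, therefore,
$$\mathbf n-\mathbf N=\mathsf hD'\varphi+O(\mathsf h^2|D\varphi|^2),\qquad|\mathbf n-\mathbf N|\le C\mathsf h|D\varphi|.$$
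Both statements are trivial when $\mathsf h|D\varphi|\ge\frac12$. Since $\operatorname{tr}_{\mathbf N^\perp}D^2\ell=0$,
$$\operatorname{tr}_SD^2\ell=D^2\ell(\mathbf N,\mathbf N)-D^2\ell(\mathbf n,\mathbf n)=2D'\log\mathsf h\cdot D'\varphi+O(|D\varphi|^2).$$
Replacing $S$ by $\mathbf N^\perp$ changes $\operatorname{tr}_SD^2\varphi$ by $O(r|D\varphi||D^2\varphi|)$. This proves part 1.

On $\Gamma_\pm$ we have $\mathcal P\log r=(m-2+2\gamma+o(1))r^{-2}\ge\nu r^{-2}$ for $r\ge R_0$, say. Solve $\mathcal Pv=1$ on a bounded domain of $\Gamma_\pm$ containing $\{r\le e^3R_0\}$. For small $\epsilon>0$, the function $\log R_0+1+\epsilon v$ exceeds $\log r+\frac12$ where $r\le R_0$. It is less than $\log r-\frac12$ where $e^2R_0\le r\le e^3R_0$.

Let $\log g$ be a convex regularized maximum of this function and $\log r$, continued by $\log r$ at infinity. Then $\mathcal P\log g\ge cr^{-2}$ on $\Gamma_\pm$. Extend $g$ with degree one. It equals $r$ near $\mathcal C$, so it is smooth off the origin. ∎

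For small $\beta>0$ define
$$w=Tg^\beta,\qquad p_0=\kappa+\beta+4,\qquad W=|w|\langle Z\rangle^{-p_0}\le C\langle Z\rangle^{-4}.$$
Apply Lemma 4.2 with $\varphi=\kappa^{-1}(\beta\log g-p_0\log\langle Z\rangle)$. Here $\mathcal P\varphi\ge c\beta r^{-2}-Cr^{-1}\langle Z\rangle^{-1}$, and the error term is at most $C(\beta r^{-1}+\langle Z\rangle^{-1})^2$. We can therefore fix $\beta<\min\{\frac18,\frac\nu2\}$ so that
$$W>0,\ \nabla W=0\quad\Longrightarrow\quad\operatorname{tr}_SD^2\log W\ge cr^{-2}-C\langle Z\rangle^{-2}.\tag{4.2}$$

*Proof of Proposition 1.2.* We adapt the maximum argument of [FH2, Proposition 5.2]. Take $B=k/2+\beta$ and let $V$ be as in (S4). Then $\int_{B_R}d^2\,\mathrm dV\le CR^{k+2+2\beta}$ for $R\ge1$.

Suppose that $w\not\equiv0$ on $\operatorname{spt}V$, and let $Z_R$ maximize $W(Z/R)$ over $\operatorname{spt}V$. Comparison with a fixed point gives $|w(Z_R)|\ge c>0$ for all $R\ge1$. Lemma 4.1 for the static flow $R^{-1}V$, together with (4.2), gives $r(Z_R)\ge c(R+|Z_R|)$.

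For large $R$, Allard's regularity theorem makes $V$ a minimal graph over $\bar{\mathcal C}$ in a ball about $Z_R$ of radius $c|Z_R|$. Elliptic estimates give $|d(Z_R)|\le C|Z_R|^{1+\beta-m/2}$. By (4.1), $|w(Z_R)|\le C|Z_R|^{2\beta-\nu}\to0$, a contradiction. So $\operatorname{spt}V\subset\bar{\mathcal C}$, and the constancy theorem gives $V=|\bar{\mathcal C}|$. ∎

### 4.2. Trapping the flow

From now on assume (S2) and (R). Let $W_z=W\circ O_z^{-1}$. Since $|DT|=\kappa|T|/\mathsf h\le Cr^{-\gamma}$, we have $|W_z-W_{z'}|\le C|z-z'|$. Define
$$\mathfrak D_z(s)=\max\Bigl\{e^{-s},\ \sup\{W_z(Z):Z\in\mathcal N_s,\ |Z|\le3e^{s/2}\}\Bigr\}.$$

**Lemma 4.3.** *There are a constant $C_0$ and a compact set $\mathcal K$ disjoint from the axis such that, for $z\in\mathcal Z$ and all large $s\le s'$,*
$$\mathfrak D_z(s')\le e^{C_0(s'-s)}\mathfrak D_z(s),\qquad\mathfrak D_z(s')\le\max\Bigl\{e^{s-s'}\mathfrak D_z(s),\ \sup_{s\le\tau\le s'}\sup_{\mathcal N_\tau\cap\mathcal K}W_z\Bigr\}.$$

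*Proof.* Maximize $e^{-\mu\tau}W_z(Z)$ over $s\le\tau\le s'$ and $Z\in\mathcal N_\tau$ with $|Z|\le3e^{\tau/2}$. We use $\mu=C_0$ for the first inequality and $\mu=-1$ for the second. If the maximum occurs at $\tau=s$, or at a point where $W_z\le e^{-\tau}$, the corresponding inequality follows. This includes the lateral boundary, where $W_z\le Ce^{-2\tau}$.

Otherwise Lemma 4.1 applies to $\log W_z-\mu\tau$. Since $Z\cdot D\log W_z=-4+p_0\langle Z\rangle^{-2}$, (4.2) gives
$$\mu+2+cr^{-2}\le C_0\langle Z\rangle^{-2}$$
for a constant $C_0$ independent of $\mu$. This is impossible for $\mu=C_0$. For $\mu=-1$ it confines the point to a fixed compact set off the axis, provided $\mathcal Z$ is small. ∎

The next lemma removes the factor $r^{-\beta}$ that is lost in passing from $w$ to $T$.

**Lemma 4.4.** *There is $\delta_1\in(0,1)$ such that the following holds for $0<\delta\le\delta_1$. Let $Q=\{r\le\delta,\ |y|^2-1\le t\le0\}$. Let $\mathcal M$ be the support of an integral Brakke flow defined near $Q$, and suppose that $|T|\le\mathsf Mr^{-1/8}$ on $\mathcal M\cap Q$. Then*
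$$T\le e^{C\delta}\max\Bigl\{\mathsf M\delta^{1/8},\ \sup_{\mathcal M\cap Q\cap\{r=\delta\}}T\Bigr\}\quad\text{on }\mathcal M\cap Q\cap\{y=0,\ t=0\}.$$
*The same holds for $-T$.*

*Proof.* Put $\varpi=1+t-|y|^2$, and consider a positive maximum of $\varpi Te^{\kappa g}$ on $\mathcal M\cap Q$. If $r=\delta$ or $\varpi\le r^{1/4}$ at that point, we are done.

Otherwise set $\varphi=g+\kappa^{-1}\log\varpi$. At the maximum,
$$|D\varphi|+|\partial_t\varphi|\le Cr^{-1/4},\qquad|D^2\varphi|\le C/r,\qquad\mathcal P\varphi\ge c/r-Cr^{-1/2}.$$
Lemmas 4.1 and 4.2, applied to $\ell+\varphi$, give $c/r\le Cr^{-1/2}$. This is false for small $\delta_1$. ∎

### 4.3. The obstruction

We use the Liouville theorem of Edelen and Székelyhidi.

**Theorem B** ([ES, Theorem 1.1 and Remark 1.2]). *Let $\mathcal C$ satisfy (S1) and be strictly minimizing. Let $V$ be a nonzero stationary integral $n$-varifold in $\mathbb R^{n+1}$ with density at infinity less than $2\Theta$. If its support lies in $\{T\ge0\}$ or in $\{T\le0\}$, then $V=|\Gamma_t\times\mathbb R^k|$ for some $t\in\mathbb R$.*

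**Proposition 4.5.** *In Lemma 2.3, assume (R), and suppose in addition that*
$$\mathfrak D_{z_i}(s_i)\le\eta_i,\qquad\Delta_i=o\bigl(\eta_i^{2+4\nu/\kappa}\bigr).$$
*Then $P=0$.*

*Proof.* Put $\Pi(y)=P(0,y)$. Since $\mathrm L_l^\nu(0)\neq0$, it suffices to show that $\Pi=0$.

Rotate the flows so that $\bar{\mathcal C}_{z_i}=\bar{\mathcal C}$. We usually omit the index $i$. Let $\lambda=\eta^{1/\kappa}$. By (2.3), we can choose a time $s\in s_i+[\frac34,1]$ at which the slice estimates hold and
$$G=o(\eta\lambda^{2\nu})=o(\lambda^{\kappa+2\nu}).\tag{4.3}$$
Write $N=N_s$ and $\mathfrak m=\mathfrak m_s$. The letter $p$ denotes fixed exponents, which may change from line to line.

**Step 1. Sharp height bounds.** The Brakke flow $t\mapsto\sqrt{1-t}\,N_{s-\log(1-t)}$ equals $N$ at $t=0$. By Lemma 4.3, its support satisfies $|T|\le C\eta r^{-\beta}\langle Z\rangle^{p_0}$ for $-1\le t\le0$ and $|Z|\le3e^{s/2}$. Apply Lemma 4.4 with $\delta=\delta_1$ about each axial point of $B_{e^{s/2}}$. With (4.1), this gives
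$$|d|\le C\eta\,r^\gamma\langle Z\rangle^{p_0}\quad\text{on }\operatorname{spt}\mathfrak m.\tag{4.4}$$

We also claim the following.

(∗) *If $Z_i=(x_i,y_i)\in\operatorname{spt}N$ converges to $(0,y)$, then every limit point of $T(Z_i)/\eta_i$ lies in the closed interval between $0$ and $\Pi(y)$.*

To prove this, fix a small $\tau>0$. Center the flow at $(0,y_i)$, dilate it by $1/\tau$, and apply Lemma 4.4. For large $i$,
$$T(Z_i)/\eta_i\le e^{C\delta}\max\bigl\{C_{\tau,y}\delta^{1/8},\ \sup T/\eta_i\bigr\}.$$
The supremum is over support points with $r=\tau\delta$, $|y'-y_i|\le\tau$ and $-\tau^2\le t\le0$. There the normalized graphs converge uniformly. Because $\gamma<0$, the function $U/(r^\gamma\phi_0)$ extends continuously to the axis, with value $\Pi$.

Use (4.1), and let $i\to\infty$, $\delta\to0$ and $\tau\to0$, in this order. We obtain $\limsup T(Z_i)/\eta_i\le\max\{0,\Pi(y)\}$. The same argument for $-T$ proves (∗).

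**Step 2. A Green identity.** Apply Lemma 2.1 with $\zeta$ a power of $\langle Z\rangle$, with and without a dyadic cutoff in $r$. By (2.2), (4.3), (4.4) and $m+2\gamma-2=2\nu$,
$$\int\langle Z\rangle^p\mathfrak e\,\mathrm d\mathfrak m\le C_p\eta^2,\qquad\int_{\{\delta\le r\le2\delta\}}\langle Z\rangle^p\mathfrak e\,\mathrm d\mathfrak m\le C_p\eta^2\delta^{2\nu}\quad(\lambda\le\delta\le1).\tag{4.5}$$

For functions of $(r,y)$, define
$$J_0=\partial_r^2+\frac{m-1}r\partial_r-\frac{\mu_0}{r^2},\qquad\mathscr L_0=J_0+\Delta_y-\tfrac12(r\partial_r+y\cdot D_y)+\tfrac12,$$
so that $\mathscr L(\psi\phi_0)=\phi_0\mathscr L_0\psi$ on $\bar{\mathcal C}$. Fix $R\ge1$ and $\alpha\in\{\gamma,\gamma^-\}$. Suppose that $\psi(r,y)$ vanishes for $r\le R\lambda$ and satisfies $\sum_{j\le3}r^j|D^j\psi|\le Cr^\alpha\langle Z\rangle^p$. Put $\Psi=\psi\phi_0$ and $X=\Psi\,Dd-d\,D\Psi$. Then
$$\begin{aligned}\operatorname{div}_\rho X&=\Psi\bigl(\operatorname{tr}_SD^2d-\tfrac12d\bigr)-d\bigl(\operatorname{tr}_SD^2\Psi-\tfrac12Z\cdot D\Psi\bigr)\\&=-d\,\phi_0\,\mathscr L_0\psi+O\bigl(\mathfrak e\,r^{\alpha-1}\langle Z\rangle^p\bigr).\end{aligned}$$
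For the second line we used (2.6), and compared $(Z,S)$ with a nearest point of $\bar{\mathcal C}$ having the same $r$ and $y$, together with its tangent plane. The points differ by $O(r\sqrt{\mathfrak e})$ and the planes by $O(\sqrt{\mathfrak e})$.

Since $2\nu+\alpha-1\le2\nu-\kappa<0$, summing (4.5) over dyadic shells bounds the integral of the error by
$$C\eta^2(R\lambda)^{2\nu+\alpha-1}\le CR^{2\nu-\kappa}\lambda^{m+\alpha-1}.$$
Also $\|X\|\le C\lambda^{\alpha-\gamma}$, so $G\|X\|=o(\lambda^{m+\alpha-1})$ by (4.3). Hence (2.4) gives
$$\limsup_{i\to\infty}\ \lambda^{1-m-\alpha}\Bigl|\int d\,\phi_0\,\mathscr L_0\psi\,\mathrm d\mathfrak m\Bigr|\le CR^{2\nu-\kappa},\tag{4.6}$$
with $C$ independent of $R$.

**Step 3. Two choices of $\psi$.** Let $\zeta$ be smooth, equal to zero on $(-\infty,1]$ and to one on $[2,\infty)$. Integration by parts gives
$$\int_0^\infty r^{\alpha'}J_0\bigl(\zeta(r/R)r^\alpha\bigr)r^{m-1}\,\mathrm dr=\alpha-\alpha'\qquad(\alpha,\alpha'\in\{\gamma,\gamma^-\},\ R>0).\tag{4.7}$$
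The function $\Xi^\alpha(x)=d\,\phi_0\,J_0(\zeta(r/R)r^\alpha)$ is smooth and supported in $\{R\le r\le2R\}$. It satisfies
$$d\,\phi_0\,J_0\bigl(\zeta(r/R\lambda)r^\alpha\bigr)=\lambda^{\alpha-1}\Xi^\alpha(x/\lambda).$$

Fix $\chi_0\in C_c(\mathbb R^k)$ with integral one. For $|y|\le e^{s/2}$ define
$$V_{i,y}=\lambda^{-1}\bigl(N-(0,y)\bigr),\qquad I_i^\alpha(y)=\int\Xi^\alpha(x)\chi_0(y')\,\mathrm dV_{i,y}(x,y'),$$
and put $I_i^\alpha(y)=0$ for other $y$. The area bound gives $|I_i^\alpha|\le C_R$. Write $\mathrm d\varrho=\rho(0,y)\,\mathrm dy$. For every polynomial $\xi(y)$, Fubini's theorem and the tail bound (2.2) give
$$\lambda^{-m}\int\xi(y)\,\Xi^\alpha(x/\lambda)\,\mathrm d\mathfrak m=\int\xi I_i^\alpha\,\mathrm d\varrho+o(1).$$

First take $\psi=\zeta(r/R\lambda)r^\gamma P$. Since $\mathscr L_0(r^\gamma P)=0$, the function $\mathscr L_0\psi$ is supported in $\{R\lambda\le r\le2R\lambda\}$. There it equals $\Pi\,J_0(\zeta(r/R\lambda)r^\gamma)+O_R(\lambda^\gamma\langle y\rangle^p)$. The last term contributes $O_R(\lambda^2)$ to (4.6). Thus
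$$\limsup_{i\to\infty}\Bigl|\int\Pi\,I_i^\gamma\,\mathrm d\varrho\Bigr|\le CR^{2\nu-\kappa}.\tag{4.8}$$

Next take $\psi=(\zeta(r/R\lambda)-\zeta(r/\delta))r^{\gamma^-}\xi(y)$, with $\delta<1$ fixed. Now $\lambda^{m+\gamma^--1}=\eta$, and
$$\mathscr L_0\psi=\xi J_0\bigl(\zeta(r/R\lambda)r^{\gamma^-}\bigr)-\xi J_0\bigl(\zeta(r/\delta)r^{\gamma^-}\bigr)+O\bigl(r^{\gamma^-}\langle y\rangle^p\mathbf 1_{\{r\le2\delta\}}\bigr).$$
By (4.4) and $\gamma+\gamma^-=2-m$, the third term contributes $O(\delta^2)$ to (4.6). By graphical convergence and (4.4), the contribution of the second converges to
$$-\int U\phi_0\,\xi\,J_0\bigl(\zeta(r/\delta)r^{\gamma^-}\bigr)\,\mathrm d\bar{\mathfrak m}.$$
The field $U_{\mathcal G}$ is orthogonal to $\phi_0$ on each link. By (4.7), this expression therefore tends to $2\nu\int\xi\Pi\,\mathrm d\varrho$ as $\delta\to0$. The constant in (4.6) does not depend on $\delta$, so
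$$\limsup_{i\to\infty}\Bigl|\int\xi\,\bigl(I_i^{\gamma^-}+2\nu\Pi\bigr)\,\mathrm d\varrho\Bigr|\le C_\xi R^{2\nu-\kappa}.\tag{4.9}$$

**Step 4. The limits at scale $\lambda$.** For fixed $R'$, Fubini's theorem and (4.3) give
$$\int_{\{|y|<R'\}}\int_{B_{R'}}|\mathbf H|^2\,\mathrm dV_{i,y}\,\mathrm dy\le C_{R'}\bigl(\lambda^2+\lambda^{2-m}G^2\bigr)\to0.$$
Pass to a subsequence along which, for almost every $y$, the inner integral tends to zero for every $R'$.

For such $y$, every subsequence of $V_{i,y}$ has a further subsequence that converges to a stationary integral varifold $V$. By (C2), its density at infinity is at most $\Theta$. By (∗) and $T(x/\lambda)=T(x)/\eta$, the values of $T$ on $\operatorname{spt}V$ lie between $0$ and $\Pi(y)$. Theorem B now gives
$$V=0,\quad\text{or}\quad V=|\Gamma_t\times\mathbb R^k|\ \text{ with $t$ between $0$ and $\Pi(y)$}.\tag{4.10}$$

Put $\mathsf b(t)=\pm b_\pm|t|^{1+2\nu/\kappa}$ for $\pm t\ge0$. We claim that
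$$\Bigl|\int_{\Gamma_t}\Xi^\gamma-2\nu\,\mathsf b(t)\Bigr|+\Bigl|\int_{\Gamma_t}\Xi^{\gamma^-}+2\nu t\Bigr|\le Ct^2R^{2\nu-\kappa}.\tag{4.11}$$
If $|t|\le cR^\kappa$, then near the support of $\Xi^\alpha$ the leaf $\Gamma_t$ is the graph of a function $u=O(|t|r^\gamma)$. By (1.2), the $\phi_0$-component of $u$ is
$$\bar u=tr^\gamma+\mathsf b(t)r^{\gamma^-}+O(t^2r^{2\gamma-1}).$$
Pulling the integral back to $\mathcal C$ gives
$$\int_{\Gamma_t}\Xi^\alpha=\int_0^\infty\bar u\,J_0\bigl(\zeta(r/R)r^\alpha\bigr)r^{m-1}\,\mathrm dr+O(t^2R^{2\nu+\alpha-1}),$$
and (4.7) proves (4.11). If $|t|\ge cR^\kappa$, each of the four terms in (4.11) satisfies the bound separately, because $|\int_{\Gamma_t}\Xi^\alpha|\le CR^{\kappa+2\nu}$ and $2\nu<\kappa$.

**Step 5. Conclusion.** Choose $C_1$ with $|\mathsf b'(t)|\le C_1(1+t^2)$, and let $\xi=C_1(1+\Pi^2)\Pi$. For $t$ between $0$ and $\Pi$,
$$\bigl|\Pi\,(\mathsf b(t)-\mathsf b(\Pi))\bigr|\le\xi\,(\Pi-t).$$
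Consider the functions
$$F_i=\bigl|\Pi\,(I_i^\gamma-2\nu\,\mathsf b(\Pi))\bigr|-\xi\,\bigl(I_i^{\gamma^-}+2\nu\Pi\bigr).$$
The case $V=0$ in (4.10) gives the same limits of $I_i^\alpha$ as the case $t=0$. Thus (4.10) and (4.11) imply $\limsup_iF_i(y)\le C\langle y\rangle^pR^{2\nu-\kappa}$ almost everywhere.

Since $|F_i|\le C_R\langle y\rangle^p$, Fatou's lemma gives $\limsup_i\int F_i\,\mathrm d\varrho\le CR^{2\nu-\kappa}$. Combining this with (4.8) and (4.9), we find
$$\Bigl|\int\Pi\,\mathsf b(\Pi)\,\mathrm d\varrho\Bigr|\le CR^{2\nu-\kappa}.$$
Letting $R\to\infty$ proves (1.3).

If $\gamma$ is even, then $\kappa$ is odd and $\Pi(-y)=-\Pi(y)$. In that case (1.3) says that $(b_++b_-)\int|\Pi|^{m/\kappa}\,\mathrm d\varrho=0$. If $\gamma$ is odd, then $b_+$ and $b_-$ have the same strict sign. In both cases $\Pi=0$. ∎

## 5. The Łojasiewicz inequality, uniqueness and rigidity

We now assume the cone hypotheses of Theorem 1.1.

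### 5.1. The local discrete inequality

Define the bounded function
$$\mathcal X(s)=0\ \text{ under (S3)},\qquad\mathcal X(s)=\min_{z\in\mathcal Z}\mathfrak D_z(s)^{2/\varsigma}\ \text{ under (R)}.$$

**Proposition 5.1.** *There are $L\ge1$, $\varepsilon_0>0$ and $C$ such that the following holds. Suppose that the flow is $\varepsilon_0$-close on $[s-2,s+L+2]$, and put $\Delta=E(s-2)-E(s+L+2)$. Then*
$$\mathcal X(s+L)\le\tfrac12\mathcal X(s)+C\Delta,\qquad|E(s)|\le C\bigl(\mathcal X(s)+\Delta\bigr)^\varsigma.\tag{5.1}$$

*Proof.* **The nonresonant case.** Take $L=1$ and $\mathcal K$ from (3.2). We claim that
$$\min_{z\in\mathcal Z}\Bigl\{\int_s^{s+1}\!\!\int_{\mathcal K}d_z^2\,\mathrm d\mathfrak m_\tau\,\mathrm d\tau+|\mathfrak q(a)|^2\Bigr\}\le C\Delta.\tag{5.2}$$
Otherwise there are $\varepsilon_i$-close flows, with $\varepsilon_i\to0$, whose minimum values $\eta_i^2$ exceed $i\Delta_i$. Comparison with $z=0$ shows that $\eta_i\to0$.

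By (3.2), the minimizers $z_i$ satisfy (2.8). Hence $z_i\to0$, and Proposition 3.2(1) gives (2.9). Lemma 2.3 then produces parameters $z_i'$ at which the expression in braces is $o(\eta_i^2)$. This contradicts minimality and proves (5.2).

Now choose $\tau\in[s,s+1]$ with $\int_{\mathcal K}d_z^2\,\mathrm d\mathfrak m_\tau+G(\tau)^2+|\mathfrak q|^2\le C\Delta$. By Lemma 2.2, (3.2) and (2.5),
$$|E(s)|\le|E(\tau)|+\Delta\le C|\mathfrak q|^{1/(1-\theta)}+C\Delta\le C\Delta^\varsigma.$$

**The resonant case.** Let $z$ minimize $\mathfrak D_z(s)$, with value $\eta$. For $s\le\tau\le s+1$, Lemma 4.3 and (4.1) give $|d_z|\le C\eta r^{\gamma-\beta}\langle Z\rangle^{p_0}$ on $\operatorname{spt}\mathfrak m_\tau$. Since $\beta<\nu$, (2.2) yields
$$\int(1+r^{-2})d_z^2\,\mathrm d\mathfrak m_\tau\le C_*\eta^2,\tag{5.3}$$
with $C_*$ independent of $L$. Choose such a $\tau$ with $G(\tau)^2\le2\Delta$. Lemma 2.1 with $\zeta=1$ and Lemma 2.2 give $|E(s)|\le C(\eta^2+\Delta)$. This proves the second inequality in (5.1).

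Suppose that, for a given $L$, the first inequality fails for all $\varepsilon_0$ and $C$. Take counterexamples with $\varepsilon_0=1/i$ and $C=i$, and let $z_i$ and $\eta_i$ be their minimizers and minimum values. By (C1) and $W\le C\langle Z\rangle^{-4}$, we have $\eta_i\le\mathfrak D_0(s_i)\to0$. Lemma 4.3 gives
$$i\Delta_i\le\mathcal X(s_i+L)\le C_L\eta_i^{2/\varsigma},\qquad\text{where}\quad 2/\varsigma=2+4\nu/\kappa.$$
In view of (5.3), Lemma 2.3 and Proposition 4.5 apply, so $P=0$.

The parameters $z_i'$ of Lemma 2.3 satisfy $\mathfrak D_{z_i'}(s_i)\le C_2\eta_i$, with $C_2$ independent of $L$. The second inequality of Lemma 4.3 gives
$$\mathfrak D_{z_i'}(s_i+L)\le\max\{C_2e^{-L}\eta_i,\ o(\eta_i)\}.$$
Fix $L$ with $C_2e^{-L}\le\frac12$. Then $\mathcal X(s_i+L)\le\frac14\mathcal X(s_i)$ for large $i$, a contradiction. ∎

### 5.2. Continuation

**Lemma 5.2.** *Suppose that the flow is $\varepsilon_0$-close on $[s_1,s_2]$ and that $E(s_1)-E(s_2)\le\delta\le\frac12$. Then*
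$$\|\mathfrak m_s-\mathfrak m_{s'}\|_*\le C\delta^{\varsigma-1/2}|\log\delta|\qquad(s,s'\in[s_1,s_2]).$$

*Proof.* Let $\tau_j=s_1+2+jL$, for those $j\ge0$ with $\tau_j+L+2\le s_2$. Put
$$\Delta_j=E(\tau_j-2)-E(\tau_j+L+2),\qquad Y_j=\mathcal X(\tau_j)+\Delta_j.$$
The intervals defining the $\Delta_j$ have bounded overlap. Summing the first inequality in (5.1) and then using the second, we get
$$\sum_{j=j_0}^{j_1}Y_j\le C\bigl(\mathcal X(\tau_{j_0})+E(\tau_{j_0}-2)-E(\tau_{j_1}+L+2)\bigr)\le C\bigl(Y_{j_0}^\varsigma+Y_{j_1}^\varsigma\bigr).\tag{5.4}$$

Given $t>0$, apply this to the first and last indices with $Y_j\le t$. It follows that $\sum_{Y_j\le t}Y_j\le Ct^\varsigma$. Since $\varsigma>\frac12$, grouping the terms dyadically by size gives
$$\sum_{Y_j\le t}\sqrt{Y_j}\le Ct^{\varsigma-1/2}.$$

By (5.1), $Y_j\le C(2^{-j}+\delta)$. Hence all but $C|\log\delta|$ indices satisfy $Y_j\le C\delta$. By (2.3), the integral of $G$ over $[\tau_j,\tau_j+L]$ is at most $C\min\{Y_j,\delta\}^{1/2}$. The remaining end intervals contribute at most $C\sqrt\delta$. Therefore $\int_{s_1}^{s_2}G\le C\delta^{\varsigma-1/2}|\log\delta|$, and (2.3) completes the proof. ∎

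*Proof of Theorem 1.1.* In part 1, the given tangent flow and (2.2) provide times $s_i\to\infty$ with $\|\mathfrak m_{s_i}-\bar{\mathfrak m}\|_*\to0$. Thus $E$ decreases to zero. Put $\delta_i=E(s_i)$.

Suppose that the flow is $\varepsilon_0$-close on $[s_i,s_i+j]$ for an integer $j\ge0$. Lemma 5.2, together with (2.3) on the next unit interval, gives
$$\|\mathfrak m_s-\bar{\mathfrak m}\|_*\le\|\mathfrak m_{s_i}-\bar{\mathfrak m}\|_*+C\delta_i^{\varsigma-1/2}|\log\delta_i|\qquad(s_i\le s\le s_i+j+1).$$
The right side is independent of $j$ and tends to zero as $i\to\infty$. For large $i$, induction on $j$ extends the bound to all $s\ge s_i$. Hence $\mathfrak m_s\to\bar{\mathfrak m}$, and every tangent flow is the static flow $|\bar{\mathcal C}|$.

In part 2, $N_s$ is defined on all of $\mathbb R^{n+1}$, and a parabolic dilation shifts $s$ by an arbitrary constant. Shift a given compact interval to the right and let the shift tend to infinity. This shows that (2.3) and Lemma 5.2 hold with $\mathfrak m_s=\rho N_s$, without the terms $e^{-s}$, with $\varepsilon_0/2$ in place of $\varepsilon_0$, and with no lower bound on $s$. By monotonicity, $\int\rho\,\mathrm dN_s\to\Theta$ as $s\to-\infty$. The same induction, run backward from times $s_i\to-\infty$, gives $\rho N_s\to\bar{\mathfrak m}$. ∎

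### 5.3. Rates and rigidity

*Proof of Theorem 1.4.* In part 1, the flow is $\varepsilon_0$-close at all large times and $Y_j\to0$. Put $S_j=\sum_{l\ge j}Y_l$. By (5.4), $S_j\le CY_j^\varsigma$, that is,
$$S_j-S_{j+1}\ge cS_j^{1/\varsigma}.$$
For $\varsigma=1$ this gives geometric decay. For $\varsigma<1$, convexity gives $S_{j+1}^{1-1/\varsigma}-S_j^{1-1/\varsigma}\ge c$, so $S_j\le Cj^{-\varsigma/(1-\varsigma)}$. Since $E(\tau_j)\le S_j$ and $E$ is monotone, the rates follow.

In part 2, consider the self-similar Brakke flow with $N_s=V$. It is $\varepsilon_0$-close at all large times, and $\Delta\to0$ as $s\to\infty$. Under (S3), (5.2) and (3.2) give a parameter $z$ with $\int d_z^2\rho\,\mathrm dV+|\mathfrak q(a)|^2=0$. Under (R), (5.1) gives $\mathcal X(s)\to0$, with the same conclusion. Thus $V$ is supported on the minimal cylinder $\bar{\mathcal C}_z$. It follows that $Z^\perp=0$ almost everywhere, so $V$ is stationary. The constancy theorem and closeness to $|\bar{\mathcal C}|$ give $V=|\bar{\mathcal C}_z|$. ∎

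## 6. Examples

*Proof of Corollary 1.3.* For $p+q\ge7$, conditions (S1)–(S4) are verified in [FH2, Propositions 5.1 and 5.2]. It remains to treat $\mathcal C_{3,3}$ and $\mathcal C_{2,4}$, for which $m=7$.

The link is a product of round spheres with $|A_\Sigma|^2=6$. Products of spherical harmonics of degrees $i$ and $j$ have $\mathcal A_\Sigma$-eigenvalue
$$6\Bigl(\frac{i(i+p-1)}p+\frac{j(j+q-1)}q-1\Bigr).$$
The only negative eigenvalue is $\mu_0=-6$. Hence (S1) holds, $\gamma_j\ge0$ for $j\ge1$, and
$$\nu=\tfrac12,\qquad\gamma=-2,\qquad\gamma^-=-3,\qquad\kappa=3>2\nu,\qquad\varsigma=\tfrac34.$$
The eigenvalue $0$ occurs only in bidegrees $(1,0)$ and $(0,1)$, which are the translation fields. This is (S2). The eigenvalue $6$ occurs only in bidegree $(1,1)$, which consists of the rotations mixing the two factors. Thus $K$ is generated by rotations.

Both cones are strictly minimizing [HS]. Their leaves can be normalized to be the graphs of $\pm(r^{-2}+\tilde b_\pm r^{-3}+O(r^{-5}))$. Since $\phi_0$ is constant, our normalization (1.1) differs from this one by a common dilation of the two leaves. Hence $b_\pm=c\,\tilde b_\pm$ with a single constant $c>0$.

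For $\mathcal C_{3,3}$, symmetry and [Sz, Proposition 3.3] give $\tilde b_+=\tilde b_-<0$. For $\mathcal C_{2,4}$, the two coefficients have opposite signs and $\tilde b_++\tilde b_-<0$, by [FTW, Proposition 1]. As $\gamma$ is even, (R) holds for both cones. Proposition 1.2 gives (S4), so Theorem 1.1 applies for every $k\ge1$.

Finally, a stationary integral varifold is a static integral Brakke flow, and its tangent flows are the static flows of its tangent cones. If $|\bar{\mathcal C}|$ is a tangent cone at infinity, the monotonicity formula bounds all area ratios. The two parts of Theorem 1.1 therefore give the last assertion. ∎
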